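\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{assuF}{Assumption (F)}
\newtheorem*{assuS}{Assumption (S)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conv}{Convention of notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pl}{\partial}
\newcommand{\oa}{\omega}
\newcommand{\vr}{\varrho}
\newcommand{\vn}{\varepsilon}
\newcommand{\ml}{\mathcal}
\newcommand{\rr}{\mathsf r}
\newcommand{\jj}{\mathsf j}
\newcommand{\sss}{\mathsf s}
\newcommand{\bL}{\mathbf L}
\newcommand{\bJ}{\mathbf J}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

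\begin{document}
\title{Infinite soliton trains are generic for a class of nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We exhibit one dimensional nonlinear Schr\"odinger equations for which a generic solution with finite variance data, of any size, contains infinitely many solitons as $t\to\infty$. The class includes explicit nonlinearities comparable to $|u|^\alpha u$, for every $1<\alpha<4/3$, and a Baire generic nonlinearity in a natural Banach space. The main ingredient is a stability theorem with no smallness condition on the energy: a soliton without internal modes or resonances survives forever under perturbations that are small in $L^2$ and only bounded in $H^1$, and also next to an arbitrary large solution that moves fast relative to it.
\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of large solutions of
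\begin{equation}\label{NLS}
i\pl_tu+\pl_x^2u+f(u)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
According to the Soliton Resolution Conjecture, a generic global solution eventually splits into solitons and radiation; see \cite{Tao}. How many solitons should one expect? For the integrable equation $f(u)=|u|^2u$ and generic localized data the number is finite \cite{BC,BJM}, although solutions with infinitely many solitons exist \cite{Ka}.

Without integrability, finite multi-solitons were constructed in \cite{MM}. Infinite soliton trains were constructed by Le Coz, Li and Tsai \cite{LLT,LT}, and Lin and Tsai \cite{LinT} extended this to trains that mix solitons of different dimensions. These trains are solved from $t=\infty$, with exponentially small errors and no radiation. The constructions give no information on which initial data lead to infinite trains, or on whether the trains persist under perturbation.

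Known stability theorems for non-integrable equations require the perturbation to be small in $H^1$ or in a stronger norm. See \cite{We,BP,Ma,Ri,CM} for one soliton and \cite{Pe,MMT} for several. Stability in $L^2$ is known for the cubic equation, through its integrability \cite{MP,KT}; for other equations the estimates below the energy norm in \cite{CKSTT} grow with time.

We prove that, for a class of non-integrable equations, infinite trains are the generic behavior. We do not know of an earlier result of this kind. Our first assumption is that of \cite{LinT}, with a restricted range of exponents.

\begin{assuF}
$f(z)=g(|z|^2)z$, where $g\in C([0,\infty),\R)\cap C^2((0,\infty))$, $g(0)=0$, and for some $1<\alpha_1\le\alpha_2<4$,
\[
|sg'(s)|+|s^2g''(s)|\le C_0(s^{\alpha_1/2}+s^{\alpha_2/2})\qquad(s>0).
\]
\end{assuF}

A \emph{bound state} is a positive even $H^1$ solution $Q=Q_\oa$ of $-Q''+\oa Q=f(Q)$, $\oa>0$. It is unique for given $\oa$, decays exponentially, and lies on a $C^2$ curve $\oa\mapsto Q_\oa$. Put
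\[
L_-=-\pl_x^2+\oa-g(Q^2),\qquad L_+=L_--2Q^2g'(Q^2).
\]
We call $Q$ \emph{admissible} if $\frac{d}{d\oa}\|Q_\oa\|_{L^2}^2>0$ and, for every real $\lambda\ne0$, the system
\begin{equation}\label{spec}
L_+Y_1=\lambda Y_2,\qquad L_-Y_2=\lambda Y_1
\end{equation}
has no nonzero solution with $Y'\in L^2$. This is the usual absence of internal modes, embedded eigenvalues and threshold resonances. Let $H^{0,1}$ be the space with norm $\|\langle x\rangle u\|_{L^2}$. As in \cite{LLT,LT,LinT}, we need a supply of small solitons.

\begin{assuS}
There are admissible bound states $Q_k$ with $\|Q_k\|_{H^{0,1}}\to0$.
\end{assuS}

\subsection{Main results}

\begin{defn}
A solution $u$ \emph{contains the soliton} $(\oa,v)$ if there are continuous functions $\theta(t),X(t)$ such that, as $t\to\infty$, $X(t)/t\to v$ and
\[
e^{-i\theta(t)}u(t,X(t)+y)\to e^{ivy/2}Q_\oa(y)\quad\text{locally uniformly in }y.
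\]
\end{defn}

\begin{thm}\label{thm:generic}
Let $f$ satisfy \textup{(F)} and \textup{(S)}. For every $N$, there is an open dense set of data in $H^{0,1}$ whose solutions contain at least $N$ solitons with distinct velocities. There is a dense $G_\delta$ set of data in $H^{0,1}$ whose solutions contain infinitely many solitons $(\oa_j,v_j)$, with $v_j\to\infty$.
\end{thm}

By time reversal, generic solutions contain an infinite train as $t\to-\infty$ as well. In particular, the data whose solutions consist of finitely many solitons and a part that tends to zero in $L^\infty$ form a meagre set. The next proposition shows that the theorem applies to many equations, with no spectral hypothesis left to check.

\begin{prop}\label{prop:ex}
Let $1<\alpha_1<4/3$. Then \textup{(F)} and \textup{(S)} hold in the following cases.
\begin{itemize}
\item[\textup{(a)}] For all sufficiently large $\Lambda$,
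\[
g(s)=\sum_{k\in\mathbb Z}\Lambda^{k\alpha_1/2}\frac{s}{s+\Lambda^k}.
\]
This superposition of saturable nonlinearities is increasing, concave, real analytic on $(0,\infty)$, and comparable to $s^{\alpha_1/2}$.
\item[\textup{(b)}] Given $\alpha_2\in[\alpha_1,4)$, for every $g$ in a dense $G_\delta$ subset of the Banach space of real $C^2$ functions on $(0,\infty)$ for which
\[
\frac{|g(s)|+|sg'(s)|+|s^2g''(s)|}{s^{\alpha_1/2}+s^{\alpha_2/2}}
\]
is bounded and tends to $0$ as $s\to0$. The norm is the supremum of this quotient.
\end{itemize}
\end{prop}

If $\alpha_2\ge2$, the space in (b) contains $g(s)=s$. So Theorem \ref{thm:generic} holds for arbitrarily small perturbations of the cubic equation. It is deduced from the following stability theorem.

\begin{thm}\label{thm:stab}
Let $f$ satisfy \textup{(F)}, let $Q=Q_{\oa_0}$ be admissible, and let $E,\vn>0$ be arbitrary. For all sufficiently large $W$ the following holds. Let $u$ solve \eqref{NLS}, and assume one of
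\begin{itemize}
\item[\textup{(I)}] $\|u(1)\|_{H^1}\le E$ and $\|u(1)-Q\|_{L^2(\R)}\le 1/W$;
\item[\textup{(II)}] $\|u(0)\|_{H^{0,1}}\le E$ and $\|u(1)-Q\|_{L^2(|x|\le4W)}\le 1/W$.
\end{itemize}
Then $u$ contains a soliton $(\oa,v)$ with $|\oa-\oa_0|+|v|\le\vn$, and
\[
\|u(t)-e^{i\theta(t)}Q(\cdot-X(t))\|_{L^2(\Omega_t)}\le\vn\qquad(t\ge1),
\]
where $\Omega_t=\R$ in case \textup{(I)} and $\Omega_t=[-Wt,Wt]$ in case \textup{(II)}.
\end{thm}

Theorem \ref{thm:stab} does not use (S). By Lemma \ref{lem:adm} it applies, for example, to all small solitons of the saturable equation $g(s)=s/(1+s)$.

\begin{rem}
Pure powers are not covered. For $|u|^\alpha u$ with $1<\alpha<4/3$, the computations in \cite{CGNT} show an internal mode, which our argument does not handle. We also do not prove genericity in the topology of $H^1$, and we make no claim about the part of the solution away from the train.
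\end{rem}

\subsection{General idea}

Multiplication by $e^{ivx/2}$ is an isometry of $H^{0,1}$. So any datum can be perturbed slightly by adding a small soliton of arbitrarily large speed. As in \cite{LLT,LT,LinT}, the large relative speed makes the interaction small for a finite time. But the rest of the solution is now unknown. It may release, at any later time, far more energy than the binding energy of the soliton, and send it toward the soliton at high frequency. The energy method cannot exclude that this destroys the soliton.

We therefore estimate the mass $\mu$ that the soliton loses. There are three steps.
\begin{enumerate}
\item The linearized flow conserves a quantity comparable to $\mu$, the number of quasi-particles. Its variation under the nonlinear flow is cubic, and is at most $\sqrt\mu\,\ml D$, where $\ml D$ is the time integral of the local energy of the perturbation.
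\item A virial estimate bounds $\ml D$ by the outgoing momentum, which is at most $\sqrt\mu$ times the $H^1$ norm. This gives only $\mu\lesssim_E\mu$. However, it shows that $\mu$ can reach a level $m$ only if some radiation, with energy $\gtrsim1$, leaves at speed $\gtrsim m^{-1/2}$.
\item This radiation never slows down, although the equation is focusing and has arbitrarily small solitons. Hence every dyadic level crossed by $\mu$ uses up a fixed amount of energy, and only boundedly many levels can be crossed.
\end{enumerate}
Step 2 follows the virial method of \cite{KMM,Ma,CM}. Step 3 is related to the monotonicity of local momentum in \cite{MMT}, which needs a nonlinearity flat at zero, and to Graf's vector field \cite{Gr}. Here the vector field is adapted to the solution by a convex projection.

Section \ref{sec:basic} gathers basic inequalities. Section \ref{sec:stress} proves the estimate behind Step 3, and Section \ref{sec:lin} treats the linearized operator. Theorems \ref{thm:stab} and \ref{thm:generic} are proved in Sections \ref{sec:stab} and \ref{sec:gen}, and Proposition \ref{prop:ex} in the appendix.

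\section{Basic inequalities}\label{sec:basic}

\begin{conv}
We identify $\mathbb C$ with $\R^2$, and write $\langle u,w\rangle=\re\int u\bar w$ and $\|\cdot\|=\|\cdot\|_{L^2}$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $f$, $Q$ and $E$, but never on $W$ or on time. We put $\alpha=\min(\alpha_1,2)$.
\end{conv}

By (F), $f\in C^2(\R^2)$ and $|f^{(k)}(z)|\lesssim|z|^{\alpha+1-k}$ for $k\le2$ and bounded $z$. Let $N=f(Q+\eta)-f(Q)-f'(Q)\eta$. For bounded $Q\ge0$ and $\eta$,
\begin{equation}\label{N}
\begin{gathered}
|N|\lesssim|\eta|^2,\qquad |f(Q+\eta)-f(Q)-f(\eta)|\lesssim Q|\eta|,\\
|\im(\bar\eta N)|\lesssim Q^{\alpha-1}|\eta|^3 .
\end{gathered}
\end{equation}
Only the last bound needs comment. If $|\eta|\le Q$, then $|N|\lesssim Q^{\alpha-1}|\eta|^2$. If $|\eta|>Q$, then $|N-f(\eta)|\lesssim Q|\eta|^\alpha\le Q^{\alpha-1}|\eta|^2$, and $\im(\bar\eta f(\eta))=0$.

We use the standard mass-subcritical Cauchy theory \cite{Ca}. Equation \eqref{NLS} is globally well posed in $L^2$. The $L^4_tL^\infty_x$ norm on $[0,1]$ is bounded in terms of the mass, and solutions on $[0,1]$ are stable under small changes of the data in $L^2$ and small forcing in $L^1_tL^2_x$. Solutions with $H^1$ data are bounded in $H^1$. If $u(0)\in H^{0,1}$, then $(x+2it\pl_x)u\in C_tL^2_x$, and its norm on $[0,1]$ is bounded in terms of $\|u(0)\|_{H^{0,1}}$.

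Let $G(s)=\int_0^sg$ and $P(s)=sg(s)-G(s)$, and define
\[
\rho=|u|^2,\qquad j=2\im(\bar uu_x),\qquad T=4|u_x|^2-\rho_{xx}-2P(\rho).
\]
If $iu_t+u_{xx}+f(u)=H$, then in the sense of distributions
\begin{equation}\label{cons}
\rho_t+j_x=2\im(\bar uH),\qquad j_t+T_x=4\re(\bar Hu_x)-2\pl_x\re(\bar Hu).
\end{equation}
Suppose $H=0$. Put $y=x/t$ and $Du=(2\pl_x-iy)u$, and define functions of $(t,y)$ by
\begin{gather*}
\rr=t\rho,\qquad \jj=t(j-y\rho)=t\im(\bar uDu),\\
\sss=t(T-2yj+y^2\rho)=t\big(|Du|^2-2P(\rho)\big)-t^{-2}\rr_{yy}.
\end{gather*}
Then \eqref{cons} becomes
\begin{equation}\label{ss}
t\rr_t+\jj_y=0,\qquad (t\jj)_t+\sss_y=0 .
\end{equation}
In particular, for smooth compactly supported $\psi(y)$,
\begin{equation}\label{psi}
\frac1t\int\psi\jj\,dy=\frac1t\int\psi'\sss\,dy-\frac d{dt}\int\psi\jj\,dy .
\end{equation}

\begin{lem}\label{lem:heat}
If $\|u(0)\|_{H^{0,1}}\le E$, then for $t\ge1$ and $t_2\ge t_1\ge1$,
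\[
\|Du(t)\|+\|u(t)\|_{L^\infty}\lesssim1,\qquad\Big|\int_{t_1}^{t_2}\!\!\int\sss\,dy\frac{dt}t\Big|\lesssim1 .
\]
\end{lem}
\begin{proof}
Let $K=\|Du\|^2$ and $\ml E=K-4\int G(\rho)\,dx$. The pseudo-conformal law reads
\[
\ml E'=-\frac2t\int\sss\,dy=-\frac2t\Big(K-2\int P(\rho)\,dx\Big).
\]
Since $2|\pl_x|u||\le|Du|$ and $\alpha_2<4$, the Gagliardo--Nirenberg inequality gives $\int(|G(\rho)|+|P(\rho)|)\,dx\le K/8+C$. Hence $K/2-C\le\ml E\le 3K/2+C$ and $t\ml E'\le C-\ml E$. As $K(1)\lesssim1$, both $\ml E$ and $K$ are bounded, and the assertions follow.
\end{proof}

\section{Almost positivity of the stress}\label{sec:stress}

The stress $\sss$ has no sign. We show that its time averages are almost nonnegative, for solutions of any size.

\begin{lem}\label{lem:pos}
Let $u$ be a solution with data in $H^1$ or $H^{0,1}$, possibly translated in space and time, and let $1\le t_1\le t_2$. Let $\Gamma\ge0$ be smooth and supported in an interval $I\subset\R$, with $\|\Gamma\|_{C^2}\lesssim1$. Suppose that on $[t_1,t_2]$, for some $K\ge1$,
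\[
\|u(t)\|+\|u(t)\|_{L^\infty}\lesssim1,\qquad\int_{\dist(x/t,I)\le5}|Du|^2\,dx\le K .
\]
Then
\[
\int_{t_1}^{t_2}\!\!\int\Gamma\sss\,dy\frac{dt}t\ge-CKt_1^{-1/16}.
\]
\end{lem}
\begin{proof}
Summing over dyadic intervals, we may assume $t_2\le2t_1$. Our constants will not depend on $I$, so by truncating $\Gamma$ we may assume that $I$ is compact. Put $\ell=t_1^{-1/2}$ and $\lambda=t_1^{1/4}$. A subscript $\ell$ denotes convolution in $y$ with an even nonnegative mollifier supported in $(-\ell,\ell)$. Let $0\le\chi\le1$ be a cutoff equal to $1$ within distance $3$ of $I$ and to $0$ beyond distance $4$, with derivatives bounded independently of $I$.

\emph{Step 1. The vector field.} Let $\mathsf m(t,y)=\int_{-\infty}^y\rr_\ell$, so that $t\mathsf m_t=-\jj_\ell$. Let $\xi(t)$ be the projection of $\mathsf m(t)$, in $L^2(\chi\,dy)$, onto the closed convex set $\{0\le\xi_y\le\lambda\Gamma\}$. Truncation preserves this set, so $0\le\xi\le\|u\|^2$. Projections are Lipschitz and monotone. Hence $\xi$ is Lipschitz in $t$ with values in $L^2(\chi\,dy)$, and $\int\chi\xi_t\mathsf m_t\ge0$ for a.e.\ $t$. By \eqref{ss}, $B=\int\chi\xi\jj_\ell$ satisfies
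\begin{equation}\label{B}
(tB)'=-t^2\int\chi\xi_t\mathsf m_t+\int(\chi\xi)_y\sss_\ell\le\int\xi_y\sss_\ell+CK,\qquad|B|\lesssim K .
\end{equation}

\emph{Step 2. The constraint is saturated near concentrations of mass.} Fix $t$. We claim that for a.e.\ $y$ with $\xi_y(y)<\lambda\Gamma(y)$,
\begin{equation}\label{light}
\int_{y-\ell}^{y+\ell}\rr\lesssim\lambda\ell .
\end{equation}
Adding constants to $\xi$ preserves the constraint, so $Z(y)=\int_{-\infty}^y\chi(\xi-\mathsf m)$ has compact support. The variational inequality says that $\int Z\vartheta\le0$ whenever $0\le\xi_y+\vartheta\le\lambda\Gamma$. Thus $Z\le0$ a.e.\ on $\{\xi_y<\lambda\Gamma\}$, and $Z\ge0$ a.e.\ on $\{\xi_y>0\}$.

On a component of $\{Z<0\}$, $\xi$ is constant and $\xi-\mathsf m$ is nonincreasing. So $Z'$ can change sign there only from positive to negative. This is impossible, since $Z$ vanishes at both endpoints. Therefore $Z\ge0$ everywhere, and $Z(y)=0$ for a.e.\ $y$ in the claim. At such a point,
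\[
0\le Z(y+3\ell)+Z(y-3\ell)-2Z(y)=\int(3\ell-|y'-y|)_+(\xi_y-\rr_\ell)(y')\,dy'.
\]
Since $\xi_y\lesssim\lambda$, this gives \eqref{light}.

\emph{Step 3. Conclusion.} If \eqref{light} holds, then on the interval $|x/t-y|\le\ell$, whose length is at least $1$,
\[
|u|^2\lesssim\lambda\ell+(\lambda\ell K)^{1/2}\lesssim(Kt_1^{-1/4})^{1/2}.
\]
Since $|P(\rho)|\lesssim|u|\rho$, and $t^{-2}\int|\pl_y^2\rr_\ell|\lesssim(t\ell)^{-2}$, we obtain
\[
\int(\Gamma-\lambda^{-1}\xi_y)\sss_\ell\ge-CKt_1^{-1/16}.
\]
By \eqref{B}, $\lambda^{-1}\int_{t_1}^{t_2}\!\int\xi_y\sss_\ell\,dy\,dt/t\ge-CK/\lambda$. Finally,
\[
\Big|\int\Gamma(\sss-\sss_\ell)\Big|=\Big|\int(\Gamma-\Gamma_\ell)\sss\Big|\lesssim\ell K+t^{-2}.
\]
Adding the three estimates proves the lemma.
\end{proof}

As a first application we cut off the part of the solution that is far from the soliton. Fix a smooth $0\le\chi_0\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. In case (II) of Theorem \ref{thm:stab}, let $U=\chi_0(x/Wt)u$. In case (I), let $U=u$. Define
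\begin{gather*}
H=iU_t+U_{xx}+f(U),\\
\sigma_0^\pm=2\im\int_{\pm x>0}\bar UH\,dx,\qquad\sigma_1^\pm=4\re\int_{\pm x>0}\bar HU_x\,dx .
\end{gather*}
The source $H$ is supported in $Wt\le|x|\le2Wt$. By \eqref{cons}, $\sigma_0^\pm$ and $\sigma_1^\pm$ are the rates at which it supplies mass and momentum on each side.

\begin{lem}\label{lem:cut}
For $W\ge1$, $t\ge1$, $t_2\ge t_1\ge1$ and $k=0,1$,
\[
\|U(t)\|_{H^1}+\|H(t)\|\lesssim1,\qquad\Big|\int_{t_1}^{t_2}\sigma_k^\pm\,dt\Big|\lesssim\frac1W .
\]
\end{lem}
\begin{proof}
In case (I), $H=0$. Consider case (II). If $\Gamma$ is smooth and compactly supported, then
\begin{equation}\label{two}
\Big|\int_{t_1}^{t_2}\!\!\int\Gamma\sss\,dy\frac{dt}t\Big|\lesssim\|\Gamma\|_{C^2}.
\end{equation}
Indeed, normalize $\|\Gamma\|_{C^2}=1$, apply Lemma \ref{lem:pos} to $1\pm\Gamma$ with $I=\R$, and use Lemma \ref{lem:heat}.

Let $\phi=y^2\chi_0(y/2W)$. By \eqref{ss}, \eqref{psi} and \eqref{two}, the quantity $\int(\phi\rr+\phi'\jj)$ changes by $O(1)$ over any time interval. Since $\phi\ge0$ and $\phi''$ is bounded, $\phi'^2\lesssim\phi$, so $|\int\phi'\jj|\lesssim(\int\phi\rr)^{1/2}$. By (II), $\int\phi\rr\lesssim1$ at $t=1$. Hence
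\begin{equation}\label{mom}
\int_{|y|\le2W}y^2\rr\,dy\lesssim1\qquad(t\ge1).
\end{equation}
Together with Lemma \ref{lem:heat}, this gives the bounds on $U$ and $H$.

Let $\psi=1_{\pm y>0}\,\pl_y[\chi_0(y/W)^2]$. The densities of mass and momentum of $U$ are $\chi_0^2\rho$ and $\chi_0^2j$. Comparing \eqref{cons} for $U$ and for $u$, and then using \eqref{psi}, we find
\begin{align*}
\sigma_0^\pm&=\frac1t\int\psi\jj=\frac1t\int\psi'\sss-\frac d{dt}\int\psi\jj,\\
\sigma_1^\pm&=\frac1t\int\psi(\sss+y\jj)=\frac1t\int\big(\psi+(y\psi)'\big)\sss-\frac d{dt}\int y\psi\jj .
\end{align*}
The weights multiplying $\sss$ are $O(1/W)$ in $C^2$, so \eqref{two} applies. By \eqref{mom}, the mass in the support of $\psi$ is $O(W^{-2})$. Hence $\int\psi\jj$ and $\int y\psi\jj$ are $O(1/W)$.
\end{proof}

\section{The linearized operator}\label{sec:lin}

Let $Q=Q_{\oa_0}$ be admissible. In this section and the next, $y$ denotes the space variable centered at the soliton. Let $\bJ$ be multiplication by $-i$, and let
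\[
\bL\eta=-\eta''+\oa_0\eta-f'(Q)\eta,\qquad\ml L=\bJ\bL,\qquad\ml L_0=\bJ(-\pl_y^2+\oa_0),\qquad\ml V=\ml L-\ml L_0.
\]
Put $\ml G_\oa=\operatorname{span}_\R\{iQ_\oa,\,Q_\oa',\,\pl_\oa Q_\oa,\,iyQ_\oa\}$. The following facts are standard consequences of $\frac d{d\oa}\|Q_\oa\|^2>0$; see \cite{We}. Zero is an isolated eigenvalue of $\ml L$, with generalized kernel $\ml G_{\oa_0}$. The complementary spectral projection $P_c$ has range $(i\ml G_{\oa_0})^\perp$. On $H^1_c=P_cH^1$, the form $\langle\bL\cdot,\cdot\rangle$ is an inner product equivalent to that of $H^1$.

Fix $\vr=\sech(\kappa y)$, with $\kappa>0$ so small that, for $\oa$ near $\oa_0$, the function $Q_\oa^{\alpha-1}$, the above basis of $\ml G_\oa$, and the $\oa$-derivatives of this basis are $O(\vr^5)$. Write $\zeta_R=\sech(y/R)$.

\begin{lem}\label{lem:res}
For every $\delta>0$ there are $B\ge1/\kappa$ and $C_\delta$ such that, for all $\tau\in\R$ and $Y\in H^1(\R,\mathbb C^2)$,
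\[
\|\vr Y\|\le\delta\|\zeta_BY'\|+C_\delta\|(\ml L-i\tau)Y\|_{L^2(-B,B)}+C_\delta\|(1-P_c)Y\| .
\]
\end{lem}
\begin{proof}
Otherwise there are $\tau_n,Y_n$ with $\|\vr Y_n\|=1$ and $\|\zeta_nY_n'\|\le1/\delta$, such that $(\ml L-i\tau_n)Y_n\to0$ in $L^2_{loc}$ and $(1-P_c)Y_n\to0$. We have $|Y_n(y)|\lesssim_\delta1+|y|^{1/2}e^{|y|/n}$. Along a subsequence, therefore, $\vr Y_n\to\vr Y$ in $L^2$, where $Y\ne0$, $Y'\in L^2$ and $(1-P_c)Y=0$.

The sequence $\tau_nY_n$ is bounded in $H^{-1}_{loc}$, so we may assume $\tau_n\to\tau\in\R$. Then $\ml LY=i\tau Y$. If $\tau\ne0$, the pair $(Y_1,-iY_2)$ solves \eqref{spec}, contrary to admissibility. If $\tau=0$, then $Y$ is a combination of $Q'$ and $iQ$, because the other solutions of $\bL Y=0$ grow exponentially. This contradicts $(1-P_c)Y=0$.
\end{proof}

The next lemma constructs the number of quasi-particles, familiar from Bogoliubov's theory. What matters is that it differs from the mass only by a localized form.

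\begin{lem}\label{lem:K}
There is a symmetric operator $\ml K$, with $\vr^{-2}\ml K\vr^{-1}:L^2\to H^1$ bounded, such that for $\eta\in H^1$,
\[
\|\eta\|^2+\langle\ml K\eta,\eta\rangle\gtrsim\|P_c\eta\|^2,\qquad\langle\ml K\eta,\ml L\eta\rangle=-\langle\eta,\ml V\eta\rangle .
\]
\end{lem}
\begin{proof}
On $H_c^1$ with the inner product $\langle\bL\cdot,\cdot\rangle$, the operator $\ml L$ is skew-adjoint and has a bounded inverse. So $\ml R(s)=(s-\ml L)^{-1}P_c$ has norm $O(\langle s\rangle^{-1})$ on $H^1$ for $s\in\R$. By the spectral theorem,
\[
\ml I:=\ml L|\ml L|^{-1}P_c=\frac1\pi\lim_{S\to\infty}\int_{-S}^S\ml R(s)\,ds,\qquad\ml I^2=-P_c .
\]
The same integral of $\ml R_0(s)=(s-\ml L_0)^{-1}$ equals $\bJ$. Applying the resolvent identity twice,
\[
\ml R-\ml R_0P_c=\ml R_0\ml VP_c\ml R_0+\ml R_0\ml V\ml R\ml V\ml R_0 .
\]
The kernel of $\ml R_0(s)$ is a combination of $k^{-1}e^{-k|y-y'|}$ with $k=\sqrt{\oa_0\pm is}$. Hence, in spaces with weight $\vr^{-2}$ or $\vr$, its norm is $O(\langle s\rangle^{-1})$ from $L^2$ to $L^2$, and $O(\langle s\rangle^{-1/2})$ from $L^2$ to $H^1$. The coefficients of $\ml V$ and the kernel of $1-P_c$ decay exponentially. So the right side above, multiplied by $\vr^{-2}$ on the left and $\vr^{-1}$ on the right, has norm $O(\langle s\rangle^{-3/2})$ from $L^2$ to $H^1$.

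It follows that
\[
\ml N:=-\bJ\ml I=\bL|\ml L|^{-1}P_c=1+\ml K,
\]
where $\ml K$ has the stated bound. Since $\bL P_c=P_c^*\bL$, the operator $\ml N$ is symmetric and nonnegative, and $\langle\ml N\eta,\ml L\eta\rangle=0$ by skew-adjointness. As $\langle\eta,\ml L_0\eta\rangle=0$, this is the stated identity. Finally, $\ml I$ and $\ml N$ are bounded on $L^2$, so
\[
\|P_c\eta\|^2=\|\ml I^2\eta\|^2\lesssim\|\ml I\eta\|^2=\|\ml N\eta\|^2\lesssim\langle\ml N\eta,\eta\rangle .\qedhere
\]
\end{proof}

\section{Stability under perturbations of large energy}\label{sec:stab}

We prove Theorem \ref{thm:stab}, treating both cases at once by means of Lemma \ref{lem:cut}. The parameters are chosen in the following order: a length $A$, a large integer $n$, a small mass $m_0$, and finally $W$. Implicit constants do not depend on $n$, $m_0$ or $W$. We write $e(t)$ for any function with $\sup|e|+\int|e|\,dt\le1/W$; all such terms will be exponentially small in $Wt$.

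\medskip
\textbf{Part 1. Modulation.} As long as $U(t)$ is close in $L^2$ to a soliton, the implicit function theorem gives
\[
U(t,x)=e^{i\theta+ivy/2}(Q_\oa+\eta)(t,y),\qquad y=x-X,\qquad\eta\perp i\ml G_\oa,
\]
with $C^1$ parameters $\oa,v,X,\theta$. At $t=1$, the quantities $\oa-\oa_0,v,X,\theta,\|\eta\|$ are $O(1/W)$. Put
\[
\beta=\dot\theta-\tfrac12v\dot X+\tfrac14v^2-\oa,\qquad M=(\dot\oa,\dot v,\dot X-v,\beta),\qquad\mu=\|\eta\|^2 .
\]
If $\tilde H$ denotes $H$ in the new frame, then
\begin{multline}\label{eta}
i\eta_t+\eta_{yy}-\oa\eta+f(Q_\oa+\eta)-f(Q_\oa)\\
=-i\dot\oa\,\pl_\oa Q_\oa+\big[i(\dot X-v)\pl_y+\beta+\tfrac12\dot vy\big](Q_\oa+\eta)+\tilde H .
\end{multline}
Let $[1,t^*)$ be the maximal interval on which
\begin{equation}\label{boot}
\mu(t)<m_0,\qquad\int_1^t|M|<m_0^{1/4}.
\end{equation}
On this interval $|X(t)|\le t$, so $\tilde H$ is supported in $|y|\ge Wt/2$. By Lemma \ref{lem:cut}, $\|\eta\|_{H^1}\lesssim1$, and hence $\|\eta\|_{L^\infty}\lesssim m_0^{1/4}$.

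Differentiate the orthogonality conditions. The terms linear in $\eta$ and not containing $M$ vanish, since $(i\ml G_\oa)^\perp$ is invariant under the linearized operator at $Q_\oa$. The matrix acting on $M$ is invertible, since $\frac d{d\oa}\|Q_\oa\|^2\ne0$. By \eqref{N},
\begin{equation}\label{M}
|M|\lesssim\|\vr\eta\|^2+e(t).
\end{equation}

In Parts 2 and 3 we fix $m\in[4^{-n}m_0,m_0]$ and $t<t^*$ such that $\mu\le m$ on $[1,t]$. We may assume $1/W\le m^2$. Since $\eta\perp Q_\oa$, Lemma \ref{lem:cut} gives $\|Q_\oa\|^2+\mu=\|U\|^2=\|Q\|^2+O(1/W)$. Thus, on $[1,t]$,
\begin{equation}\label{om}
|\oa-\oa_0|\lesssim m,\qquad\|(1-P_c)\eta\|\lesssim m\|\vr\eta\|.
\end{equation}
Define
\[
\ml D(t)=\int_1^t\|\vr\eta\|_{H^1}^2\,dt',\qquad I_R(t)=R\int\tanh(y/R)\,j[\eta]\,dy,
\]
where $j[\eta]=2\im(\bar\eta\eta_y)$. Note that $|I_R|\lesssim R\sqrt\mu$.

\medskip
\textbf{Part 2. Local energy is bounded by outgoing momentum.} We claim that, for a suitable $A$,
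\begin{equation}\label{D}
\ml D(t)\le CI_A(t)+Cm .
\end{equation}

\emph{Step 1.} Apply \eqref{cons} to \eqref{eta}, treating everything except $i\eta_t+\eta_{yy}+f(\eta)$ as a source. The terms $\oa\eta$ and $\beta\eta$ contribute nothing. The terms $(\dot X-v)\eta_y$ and $\dot vy\eta$ contribute $O(R\sqrt\mu\,|M|)$. The localized terms are estimated by \eqref{N}, \eqref{M} and $|R\tanh(y/R)|\le|y|$. For $1\le R\le1/m$, with constants independent of $R$, we obtain
\begin{equation}\label{vir}
\begin{aligned}
\dot I_R={}&\int\big(4\zeta_R^2|\eta_y|^2-(\zeta_R^2)''|\eta|^2-2\zeta_R^2P(|\eta|^2)\big)\\
&+O\big(\|\vr\eta\|\|\vr\eta\|_{H^1}+R\sqrt\mu\,\|\vr\eta\|^2\big)+R\sum_\pm\pm(\sigma_1^\pm-v\sigma_0^\pm)+O(e(t)).
\end{aligned}
\end{equation}
By Lemma \ref{lem:cut}, and an integration by parts in time using \eqref{boot}, the sum over $\pm$ has integral $O(1/W)$ over every time interval.

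\emph{Step 2.} Let $R=A\ge2/\kappa$ and $z=\zeta_A\eta$. The first two terms in \eqref{vir} add up to $4\|z_y\|^2-2A^{-2}\|\zeta_Az\|^2$. From $|z(y)-z(0)|^2\le|y|\,|\int_0^y|z_y|^2|$ and $\int_0^\infty y\zeta_A^2=A^2\log2$, we get
\[
2A^{-2}\|\zeta_Az\|^2\le3\|z_y\|^2+CA^{-1}|z(0)|^2 .
\]
Also $|z(0)|^2\lesssim\|\vr\eta\|\|\vr\eta\|_{H^1}$. Uniformly in $A$, these give
\begin{equation}\label{cmp}
\|\vr\eta\|_{H^1}+\|\zeta_{A/2}\eta_y\|\lesssim\|z_y\|+\|\vr\eta\| .
\end{equation}
For the nonlinear term we argue as in \cite{KMM}. Integration by parts gives $\int e^{a|y|}F^2\le4a^{-2}\int e^{a|y|}F'^2$ for $a>0$. With $a=\alpha/A$ and $F=|z|^{1+\alpha/2}$,
\[
\int\zeta_A^2|\eta|^{2+\alpha}\lesssim A^2\|\eta\|_{L^\infty}^\alpha\|z_y\|^2 .
\]
So if $m_0$ is small in terms of $A$, integration of \eqref{vir} yields
\begin{equation}\label{z}
\frac12\int_1^t\|z_y\|^2\le I_A(t)+C\int_1^t\|\vr\eta\|^2+C_Am,
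\end{equation}
with $C$ independent of $A$.

\emph{Step 3.} Given $\delta$, take $B$ from Lemma \ref{lem:res} and let $A=2B$. On $(-B,B)$ we have $\eta_t=\ml L\eta+F$, where by \eqref{N}, \eqref{M} and \eqref{om},
\[
\|F\|_{L^2(-B,B)}\le C_B\big(m_0^{1/4}\|\vr\eta\|+e(t)\big).
\]
Multiply $\eta$ by a Lipschitz time cutoff supported in $[1,t]$ and equal to $1$ on $[2,t-1]$. Apply Lemma \ref{lem:res} to the Fourier transform in time, and use Plancherel's theorem. The two end intervals contribute $O(m)$. For small $m_0$ we get
\[
\int_1^t\|\vr\eta\|^2\le C\delta^2\int_1^t\|\zeta_B\eta_y\|^2+C_\delta m,
\]
with $C$ independent of $\delta$. Fix $\delta$ small. Together with \eqref{cmp} and \eqref{z}, this proves \eqref{D}. From now on $A$ is fixed, and constants may depend on it.

\medskip
\textbf{Part 3. The loss of mass is cubic.} We claim that
\begin{equation}\label{mu}
\mu(t)\lesssim\sqrt m\,\ml D(t)+m^2,\qquad|\mu(t)-\mu(t')|\lesssim m(t-t')+m^2\quad(1\le t'\le t).
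\end{equation}
Pair \eqref{eta} with $i\eta$. The bracket acting on $\eta$ contributes nothing. By \eqref{N}, \eqref{M} and \eqref{om},
\[
\dot\mu=2\langle\eta,\ml V\eta\rangle+O\Big(\int\vr^5|\eta|^3+\sqrt m\,\|\vr\eta\|^2\Big)+\sigma_0^++\sigma_0^-+O(e(t)).
\]
Since $\eta$ is bounded, this implies the second inequality in \eqref{mu}. Next,
\[
\int\vr^5|\eta|^3\lesssim\|\eta\|\|\vr\eta\|_{L^\infty}^2\lesssim\sqrt m\,\|\vr\eta\|_{H^1}^2 .
\]
In the same way, using $|N|\lesssim|\eta|^2$ and the localization of $\ml K$,
\[
\frac d{dt}\langle\ml K\eta,\eta\rangle=2\langle\ml K\eta,\ml L\eta\rangle+O\big(\sqrt m\,\|\vr\eta\|_{H^1}^2+e(t)\big).
\]
By Lemma \ref{lem:K}, the quadratic terms cancel in the sum. By the same lemma and \eqref{om}, $\mu+\langle\ml K\eta,\eta\rangle\gtrsim\mu$. Integrating, and using Lemma \ref{lem:cut}, we get the first inequality in \eqref{mu}.

\medskip
\textbf{Part 4. Each level of mass costs energy.} Suppose $t^*<\infty$. By \eqref{M} and \eqref{D}, $\int_1^{t^*}|M|\lesssim\sqrt{m_0}$. So it is the first condition in \eqref{boot} that fails, and $\mu(t^*)=m_0$. Let $\rho_U,j_U$ be the densities of $U$. We claim that there are $c_1,c_2>0$, independent of $n$ and $m_0$, such that for every $m\in[4^{-n}m_0,m_0]$,
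\begin{equation}\label{cost}
w\int\big(|j_U|-w\rho_U\big)_+(t^*,x)\,dx\ge c_2,\qquad\text{where }w=c_1m^{-1/2}.
\end{equation}
Below, $o(1)$ refers to $m_0\to0$ with $n$ fixed and $W$ large.

\emph{Step 1. Emission.} Let $t_m\le t^*$ be the first time at which $\mu=m$. By the second inequality in \eqref{mu}, $t_m>1+c$ and $\mu\ge m/2$ on $[t_m-c,t_m]$, for some fixed $c\in(0,1)$. On this interval, \eqref{mu} gives $\ml D\gtrsim\sqrt m$, and then \eqref{D} gives $I_A\gtrsim\sqrt m$.

Let $L=m^{-1/8}$. Integrating \eqref{vir} with $R=L$ over the same interval, we find a time $t'$ in it with $\|\zeta_L\eta_y(t')\|^2\lesssim L\sqrt m=m^{3/8}$. At this time,
\[
\int_{|y|\le2L}|j[\eta]|=o(\sqrt m).
\]
So the momentum in $I_A(t')$ lies in $|y|\ge2L$, on the right or on the left. By symmetry, suppose it is on the right. For $y\ge L$ the soliton is exponentially small in $L$, and $j_U$ equals $j[\eta]+v|\eta|^2$ up to such errors. Hence, at time $t'$, with a fixed $c_0>0$,
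\begin{equation}\label{emit}
\int_{y\ge2L}j_U\ge c_0\sqrt m,\qquad\int_{L\le y\le2L}|j_U|=o(\sqrt m),\qquad\int_{y\ge L}\rho_U\le2m .
\end{equation}
Put $c_1=c_0/16$ and $w=c_1m^{-1/2}$.

\emph{Step 2. Persistence.} Fix a smooth $\Gamma_0\ge0$ supported in $(1,2)$, with integral $1$. Let $\psi''(p)=w^{-1}\Gamma_0(p/w)$, with $\psi=0$ for $p\le w$. Then
\begin{equation}\label{leg}
0\le\psi'\le1,\qquad w\psi'\le p\psi'-\psi\le2w\psi' .
\end{equation}
For $t'\le t\le t^*$, put $\tau=t-t'+L/w$, $p=(x-X(t'))/\tau$, and
\[
\ml F(t)=\int\big[\psi'(p)j_U-(p\psi'(p)-\psi(p))\rho_U\big]\,dx .
\]
At $t=t'$, the region $w\le p\le2w$ is $L\le y\le2L$. By \eqref{emit} and \eqref{leg}, $\ml F(t')\ge c_0\sqrt m/2$.

If $W$ is large, the region $w-5\le p\le2w+5$ stays inside $|x|\le Wt$, where $U=u$. Let $\rr,\sss$ be the densities of Section \ref{sec:basic} for $u$, in the variables $(\tau,p)$. By \eqref{cons} and \eqref{ss},
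\[
\dot{\ml F}=\frac1\tau\int\psi''\sss\,dp+\sigma_1^+-\bar w\sigma_0^+,\qquad\bar w=\int p\psi''\,dp\le2w .
\]
The last two terms have integral $O(w/W)$.

The support of $\psi''(p)$ stays at distance at least $L/2$ from the soliton, so it carries mass $O(m_0)$. Discarding the positive term $|Du|^2$ in $\sss$, we get
\[
\int\psi''\sss\,dp\ge-Cm_0\big(w^{-1}+w^{-3}\tau^{-2}\big).
\]
Thus the times with $L/w\le\tau\le w^{64}$ decrease $\ml F$ by at most $Cm_0w^{-1}\log w+O(w/W)$, which is $o(\sqrt m)$.

For $\tau\ge w^{64}$ we apply Lemma \ref{lem:pos}, with $\Gamma=\psi''$ and $I=[w,2w]$. By Lemma \ref{lem:cut} we may take $K\lesssim w^2$. So these times decrease $\ml F$ by at most $Cw^2w^{-4}+O(w/W)$, which is again $o(\sqrt m)$.

Therefore $\ml F(t^*)\ge c_0\sqrt m/4$. By \eqref{leg}, $\ml F\le\int(|j_U|-w\rho_U)_+$. This proves \eqref{cost} with $c_2=c_0c_1/4$.

\medskip
\textbf{Part 5. Conclusion.} Apply \eqref{cost} with $m=4^{-k}m_0$ and $w_k=2^kc_1m_0^{-1/2}$, for $k=1,\dots,n$. Summing a geometric series, we have pointwise
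\[
\sum_kw_k\big(|j_U|-w_k\rho_U\big)_+\le|j_U|\sum_{w_k<|j_U|/\rho_U}w_k\le\frac{2j_U^2}{\rho_U}\le8|U_x|^2 .
\]
Hence $nc_2\le8\|U_x(t^*)\|^2\lesssim1$. This is false if $n$ is large. So $t^*=\infty$.

Now \eqref{boot} holds for all $t\ge1$, which gives the $L^2$ estimate of the theorem if $m_0$ is small. Since $M$ is integrable, $\oa(t)$ and $v(t)$ converge, with limits within $\vn$ of $(\oa_0,0)$, and $X(t)/t\to\lim v(t)$. By \eqref{D}, $\|\vr\eta\|^2$ is integrable in time, and by \eqref{eta} it has a bounded derivative. So it tends to zero. As $\eta$ is bounded in $H^1$, it follows that $\eta\to0$ locally uniformly. This completes the proof of Theorem \ref{thm:stab}.\qed

\section{Generic infinite soliton trains}\label{sec:gen}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For $N\ge1$, let $\ml O_N\subset H^{0,1}$ be the interior of the set of data whose solutions contain a soliton of velocity greater than $N$. We show that $\ml O_N$ is dense.

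Let $u_0\in H^{0,1}$ and $0<\delta<1$, and let $u$ be the solution with datum $u_0$. By (S), there is an admissible $Q=Q_{\oa_0}$ with $\|Q\|_{H^{0,1}}<\delta$. Take $W$ from Theorem \ref{thm:stab}, with $E=\|u_0\|_{H^{0,1}}+2$ and $\vn=1$. For $v>0$ put
\[
R^v=e^{i(\oa_0t+vx/2-v^2t/4)}Q(x-vt),
\]
and let $u^v$ be the solution with datum $u_0+e^{ivx/2}Q$. This datum is within $\delta$ of $u_0$, for every $v$.

By (F),
\[
\|f(u+R^v)-f(u)-f(R^v)\|\lesssim\|uR^v\|\,(1+\|u\|_{L^\infty})^{\alpha_2-1}.
\]
For each $t>0$, $\|u(t)R^v(t)\|\to0$ as $v\to\infty$. Since $u\in L^4_tL^\infty_x$ and $\alpha_2<4$, dominated convergence shows that the left side tends to zero in $L^1(0,1)$. By the stability of the Cauchy problem,
\[
\|u^v(1)-u(1)-R^v(1)\|\to0 .
\]
Moreover $\|u(1)\|_{L^2(|x-v|\le4W)}\to0$. Fix $v>N+1$ so large that
\begin{equation}\label{open}
\|u^v(1)-R^v(1)\|_{L^2(|x-v|\le4W)}<1/W .
\end{equation}

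The Galilean transformation
\[
u\mapsto e^{-i(\oa_0+vx/2+v^2t/4)}u(t,x+vt)
\]
preserves \eqref{NLS} and the $H^{0,1}$ norm of the initial datum, and it sends $R^v(1)$ to $Q$. So \eqref{open} is hypothesis (II) of Theorem \ref{thm:stab} in the new frame. Hence $u^v$ contains a soliton of velocity at least $v-1>N$. Both \eqref{open} and the strict bound $\|u^v(0)\|_{H^{0,1}}<E$ are open conditions on the datum. Thus $u^v(0)\in\ml O_N$, and $\ml O_N$ is dense.

By Baire's theorem, $\bigcap_N\ml O_N$ is a dense $G_\delta$, and its elements contain solitons of arbitrarily large velocity.

For the first assertion, repeat the construction $N$ times, with $\delta$ so small at each step that the earlier open conditions are preserved, and with each velocity exceeding the previous one by more than $2$. This gives an open set, arbitrarily close to $u_0$, of data whose solutions contain $N$ solitons with distinct velocities.
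\end{proof}

\appendix
\section{Admissible bound states}

We prove Proposition \ref{prop:ex}. The argument uses the factorization of \cite{CGNT}, in the form found by Martel \cite{Ma} for the cubic--quintic equation and extended by Rialland \cite{Ri}. Define
\[
\|r\|_*=\sup_{0<s\le4}s^{-1/2}\big(|r(s)|+|sr'(s)|+|s^2r''(s)|\big).
\]

\begin{lem}\label{lem:adm}
There is $\delta_0>0$ with the following property. If $g$ satisfies \textup{(F)} and
\begin{equation}\label{near}
\|g(s)-s+\vn s^2\|_*<\delta_0\vn\qquad\text{for some }0<\vn\le\delta_0,
\end{equation}
then there is an admissible bound state with $\oa=1$, and $Q\le Ce^{-|x|}$ with an absolute constant $C$.
\end{lem}
\begin{proof}
Let $\gamma(s)=G(s)/s=s/2+O(\vn\sqrt s)$. The first root of $\gamma=1$ is simple and close to $2$. So $Q'^2=Q^2(1-\gamma(Q^2))$ defines a bound state with $Q\le Ce^{-|x|}$, which tends uniformly to $\sqrt2\sech x$ as $\delta_0\to0$. The potential in $L_+$ also converges uniformly. On even functions $\pl_\oa Q=-L_+^{-1}Q$, so $\frac d{d\oa}\|Q_\oa\|^2>0$, as in the cubic case.

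\emph{Step 1. Factorization.} Let $b=-Q'/Q$, $S=\pl_x+b$ and $k=Q^2g'(Q^2)$, and evaluate $g,\gamma$ at $Q^2$. Then
\[
b^2=1-\gamma,\qquad b'=g-\gamma,\qquad b''=2b(b'-k).
\]
Put $M_\pm=-\pl_x^2+1+a_\pm$, where $a_+=g-2\gamma$ and $a_-=5g-6\gamma-2k$. Expanding with these three identities gives
\[
L_-=S^*S,\qquad M_+=SS^*,\qquad SL_+S^*=S^*M_-S .
\]
Hence $S^2L_+L_-=M_+M_-S^2$. The function $g(s)=s$ contributes nothing to $a_\pm$. So by \eqref{near},
\begin{equation}\label{apm}
a_+=-\tfrac13\vn Q^4+O(\delta_0\vn e^{-|x|}),\qquad a_-=\vn Q^4+O(\delta_0\vn e^{-|x|}),
\end{equation}
and $|a_\pm'|\lesssim\vn e^{-|x|}$.

Suppose $Y\ne0$ is a real solution of \eqref{spec} with $Y'\in L^2$. We may assume $\lambda>0$. Put $Z_2=S^2Y_2$ and $Z_1=\lambda^{-1}M_-Z_2$. Then
\begin{equation}\label{Z}
M_+Z_1=\lambda Z_2,\qquad M_-Z_2=\lambda Z_1 .
\end{equation}
Moreover $Z\ne0$, since $\ker S^2=\operatorname{span}\{Q,xQ\}$ is annihilated by $L_+L_-$.

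The coefficients of \eqref{spec} converge exponentially. By the asymptotic theory of linear ODEs, at each end $(Y,Y')$ converges exponentially to a limit $(Y_\infty,0)$. Here $Y_\infty=0$, unless $\lambda=1$ and its two components are equal. Using \eqref{spec}, $Z$ and $Z'$ are linear combinations of $Y$ and $Y'$ with exponentially convergent coefficients. In view of \eqref{Z}, the same description holds for $Z$.

\emph{Step 2. A virial identity.} Multiply the equations \eqref{Z} by $2xZ_1'+Z_1$ and $2xZ_2'+Z_2$ respectively, add, and integrate. The boundary terms vanish by Step 1, and we get
\begin{equation}\label{Zv}
2\|Z'\|^2=\int x\,(a_+'Z_1^2+a_-'Z_2^2).
\end{equation}
Normalize $\|Z'\|^2+|Z(0)|^2=1$. Since $|Z(x)-Z(0)|\le|x|^{1/2}\|Z'\|$, \eqref{Zv} gives $\|Z'\|\lesssim\sqrt\vn$. The bounded function $Z_1-Z_2$ satisfies
\[
(-\pl_x^2+1+\lambda)(Z_1-Z_2)=a_-Z_2-a_+Z_1,
\]
so $|Z_1(0)-Z_2(0)|\lesssim\vn$. Hence $Z_1(0)^2$ and $Z_2(0)^2$ are both $\frac12+O(\vn)$. By \eqref{apm}, the right side of \eqref{Zv} equals
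\[
-\frac12\int(a_++a_-)+O(\vn^{3/2})=-\frac\vn3\int Q^4+O(\delta_0\vn+\vn^{3/2}).
\]
This is negative if $\delta_0$ is small, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Suppose that $s\mapsto\oa^{-1}g(a^2s)$ satisfies \eqref{near}, for some $a>0$ and $0<\oa\le1$. By scaling, $g$ then has an admissible bound state $Q$ with
\[
\|Q\|_{H^{0,1}}^2\lesssim a^2\oa^{-3/2}.
\]
So it suffices to find such pairs $(a,\oa)$ with $a^2\oa^{-3/2}\to0$.

(a) The function $h(s)=s/(1+s)$ satisfies $|h|+|sh'|+|s^2h''|\lesssim\min(s,1)$. Hence $g(s)=\sum_k\Lambda^{k\alpha_1/2}h(s/\Lambda^k)$ satisfies (F) with $\alpha_2=\alpha_1$, and it has the stated properties. Fix $\vn$ so small that $\vn^{-1}h(\vn s)$ satisfies \eqref{near}. For the terms with $k<0$ use $\min(s,1)\le\sqrt s$. Then
\[
\|\vn^{-1}g(\vn s)-\vn^{-1}h(\vn s)\|_*\lesssim_\vn\sum_{k\ge1}\big(\Lambda^{-k(1-\alpha_1/2)}+\Lambda^{-k(\alpha_1-1)/2}\big),
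\]
which tends to zero as $\Lambda\to\infty$. So $\vn^{-1}g(\vn s)$ satisfies \eqref{near} for large $\Lambda$. Since $g(\Lambda s)=\Lambda^{\alpha_1/2}g(s)$, we may take $a^2=\vn\Lambda^{-k}$ and $\oa=\vn\Lambda^{-k\alpha_1/2}$ for any $k\ge1$. Then $a^2\oa^{-3/2}\to0$ as $k\to\infty$, because $\alpha_1<4/3$.

(b) Every element of the space satisfies (F). Fix $\nu\in(\alpha_1,4/3)$ and $\vn=\delta_0$. Let $\ml U_k$ be the set of $g$ such that $a^{-\nu}g(a^2s)$ satisfies \eqref{near} for some $a<1/k$. It is open, since $\alpha_1\ge1$.

To see that $\ml U_k$ is dense, first approximate $g$ by a function that vanishes near $0$. This is possible because the quotient defining the norm tends to $0$ there. Then add $a^\nu h(s/a^2)$, where $h$ is now a fixed smooth compactly supported function equal to $s-\vn s^2$ on $[0,4]$. The added term has norm $O(a^{\nu-\alpha_1})$, and for small $a$ the sum belongs to $\ml U_k$.

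Thus $\bigcap_k\ml U_k$ is a dense $G_\delta$. Its elements satisfy (S), since $a^{2-3\nu/2}\to0$ as $a\to0$.
\end{proof}

\end{document}
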